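# Compact Brownian complexes: gluing Brownian disks along their boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach Brownian disks to a finite graph, allowing any number of them to meet along an edge. We show that, whatever the joint law of the disks, the metric gluing is homeomorphic to the corresponding two-dimensional cell complex. For independent disks, we characterize the glued metric and prove that it is the scaling limit of complexes built from Boltzmann triangulations, quadrangulations, or bipartite maps with regular critical weights. Every compact connected polyhedron of pure dimension two thus carries a Brownian geometry. In the case of the sphere, this extends to triangulations the scaling limit of self-avoiding loops and walks that Gwynne and Miller obtained for quadrangulations. The proofs do not use Liouville quantum gravity.

## 1 Introduction

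### 1.1 Motivation

Large random planar maps converge to the Brownian sphere [LG1, Mi]. Bettinelli and Miermont [BM] constructed its analogue with a boundary, the Brownian disk, as a first step toward a Brownian geometry for every topology. Orientable surfaces are treated in [BM2]. These constructions glue pieces along geodesics.

In [BM, Section 1.6], they ask what happens when disks are glued along their *boundaries*, which have Hausdorff dimension 2. There are two difficulties. A path that changes sides very often might be arbitrarily short, so that the glued metric collapses. Even if it does not collapse, the glued discrete maps might have microscopic shortcuts that the glued limits do not see.

Gwynne and Miller answered the question for two independent sides. In [GM1], they identify the glued metric with that of a Liouville quantum gravity surface cut by an $\mathrm{SLE}_{8/3}$ curve. In [GM2, GM3], they prove that glued quadrangulations converge to it. See also [HM, AnHS, Top] for further results on two-sided seams. The first of these arguments relies on conformal welding, and so requires the result to be a surface. The second is a long peeling analysis of quadrangulations.

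We solve the gluing problem for every finite pattern, with any number of sheets along a seam. We also prove a convergence theorem that does not depend on the discrete model.

### 1.2 Complexes

Let $G$ be a finite connected graph, with loops and multiple edges allowed, whose edges $e$ have lengths $\ell_e>0$. We view $G$ as a compact space with length measure $\lambda$.

A *face* $f$ is a closed walk along the edges, written as a unit speed map $\varphi_f:\mathbb R/L_f\mathbb Z\to G$, with $L_f>0$ and $\varphi_f(0)$ a vertex. A face may use an edge several times, in either direction. We fix finitely many faces which together use every edge. Attaching a closed disk along each of them gives a cell complex $K$. Every compact connected polyhedron of pure dimension two arises in this way.

For each $f$, let $(\mathbf D_f,d_f)$ be a Brownian disk of perimeter $L_f$, with its boundary parametrization $\beta_f:\mathbb R/L_f\mathbb Z\to\partial\mathbf D_f$. Its area may be fixed or random. Identifying $\beta_f(s)$ with $\varphi_f(s)\in G$, for all $f$ and $s$, gives a topological space $\mathbf K\supset G$ homeomorphic to $K$.

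The *metric gluing* $D^*$ is the largest pseudo-metric on $\mathbf K$ for which all the maps $\mathbf D_f\to\mathbf K$ are 1-Lipschitz [BBI, Chapter 3].

### 1.3 The glued metric

The first result makes no independence assumption.

**Theorem 1.** *For any joint law of the disks, $D^*$ is almost surely a geodesic metric inducing the topology of $\mathbf K$. The Hausdorff dimension of $(\mathbf K,D^*)$ is $4$, and that of $(G,D^*)$ is $2$.*

When the disks are independent, we call $(\mathbf K,D^*)$ the *Brownian complex*. Its metric is characterized as follows.

**Theorem 2.** *Suppose that the disks are independent. Almost surely, $D^*$ is the only length metric $D$ on $\mathbf K$ that induces its topology and has the following two properties.*

- *(a) Every point outside $G$ has a neighborhood on which $D$ equals the metric of the disk containing that point.*
- *(b) Every path of finite $D$-length meets $G$ in a set of zero $\lambda$-measure.*

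*Moreover, every $D^*$-geodesic spends zero time in $G$.*

Some regularity of the attaching maps is needed, and we find the threshold on the Hölder scale.

**Proposition 3.** *Take two free Brownian disks of perimeter $1$, with any joint law, and a deterministic increasing homeomorphism $\chi$ of $[0,1]$. Identify $\beta_1(\chi(s))$ with $\beta_2(s)$ for all $s$.*

*If $\chi$ is $\alpha$-Hölder for some $\alpha>1/2$, then the metric gluing is almost surely homeomorphic to the sphere. For every $\alpha\in(0,1/2)$, there is an $\alpha$-Hölder $\chi$ for which the whole seam almost surely collapses to a point.*

### 1.4 Convergence of discrete complexes

Divide each edge $e$ into $n_e$ equal parts, where $n_e/n\to\ell_e$ as $n\to\infty$. Call the resulting graph $G_n$. The face $f$ becomes a closed walk in $G_n$, with $p_f^n$ steps.

Let the $M_f^n$ be independent random rooted planar maps with simple boundaries of lengths $p_f^n$. Attach them along these walks. This gives a cellulation $K_n$ of $K$, which we endow with the graph distance on its vertices.

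We use two assumptions, each of which concerns one map at a time.

**(A)** There is a constant $c>0$ such that, for each $f$, the space $(c\sqrt n)^{-1}M_f^n$ and its boundary curve converge in distribution to a Brownian disk $(\mathbf D_f,d_f,\beta_f)$ of perimeter $L_f$.

The topology here is the Gromov–Hausdorff-uniform one. It asks for correspondences with vanishing distortion that match the boundary vertex of index $\lfloor tp_f^n\rfloor$ with $\beta_f(tL_f)$, for all $t\in[0,1]$.

**(B)** There is a constant $C$ with the following property. Let $S,T$ be two boundary arcs of $M_f^n$, separated on both sides by at least $m\ge1$ edges, where $T$ has at least three edges. Then
$$\mathbb P\big(d_{M_f^n}(S,T)\le r\big)\le C\,\frac{r+1}{\sqrt m},\qquad r\ge0 .$$

**Theorem 4.** *Under* (A) *and* (B),
$$(c\sqrt n)^{-1}K_n\xrightarrow[n\to\infty]{(d)}(\mathbf K,D^*)$$
*for the Gromov–Hausdorff topology. The correspondences can be chosen to match each point of $G$ with a nearest vertex of $G_n$.*

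### 1.5 Universality

We consider three families of maps with prescribed perimeter $p$.

1. Critical Boltzmann triangulations of the $p$-gon, either with loops allowed or loopless.
2. Critical Boltzmann quadrangulations with a simple boundary.
3. Bipartite maps with the Boltzmann law $\mathbb W_{p/2}(q;\cdot)$ of [BM, Section 1.4], where $q$ is any regular critical weight sequence.

The boundary in the third family is not simple, so we add a *collar*: a new cycle of length $p$ in the root face, whose $i$-th vertex is joined to the $i$-th boundary corner. In families 2 and 3, the perimeters $p_f^n$ must be even.

**Theorem 5.** *These three families satisfy* (A) *and* (B), *with free Brownian disks as limits and with $c=\sqrt{2/3}$, $1$ and $1/\sqrt3$ respectively. Hence, for every $K$, the three kinds of discrete complexes converge to the same Brownian complex. In the third family, the sequence $q$ may vary from face to face.*

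Take for $G$ a cycle bounding two faces, or a segment that a single face traverses in both directions. Cutting a map along a self-avoiding loop or walk inverts the gluing, and we obtain the following.

**Corollary 6.** *Choose a triangulation of the sphere (loops allowed) together with a rooted self-avoiding loop of length $n$, with probability proportional to $(12\sqrt3)^{-\#\mathrm{vertices}}$. After division of distances by $\sqrt{2n/3}$, this curve-decorated space converges in distribution to the gluing of two independent free Brownian disks of perimeter $1$.*

*For a self-avoiding walk of length $n$, the limit is a free Brownian disk of perimeter $2$ whose boundary is folded in half.*

The first limit is the one found for quadrangulations in [GM3, Theorem 1.5]. It is described in terms of the $\mathrm{SLE}_{8/3}$ loop in [AnHS].

### 1.6 Further comments and organization of the paper

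The proof of Theorem 1 rests on the following observation. The jumps of a path between boundary points must *cover* a path of $G$. A jump of length $r$ over a typical point costs about $\sqrt r$, which is much more than $r$. So covering a set of positive measure has a positive cost, however the disks depend on each other.

Theorem 2 requires an estimate at *every* point of $G$. We obtain it from two inputs. First, slices give exact independence between disjoint boundary arcs. Second, Le Gall's five-dimensional Bessel process [LG2] gives an exponent $3/2$ for unusually cheap jumps, and this exceeds the dimension $1$ of the parameter set. Theorem 4 then needs only a first moment estimate in the discrete setting.

Several ideas come from earlier work. The slices are those of [BG, LG1, BM, BM2]. Proving a Lipschitz comparison first, and then improving its constant to $1$, is the strategy of [GM2]. The proof of (B) adapts the fences of Caraceni and Curien [CC]. The convergence of a single disk is taken from the literature. We do not treat discrete complexes with an exactly prescribed area.

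Section 2 studies the boundary metric of one disk. Section 3 proves Theorem 1 and Proposition 3. Sections 4, 5 and 6 prove Theorems 2, 4 and 5.

## 2 The boundary of a Brownian disk

### 2.1 Definition and known properties

We recall the construction of [BM, Section 2]. Let $X$ be a Brownian motion conditioned to first hit $-L$ at time $A$. Let $\underline X$ be its running minimum, and $T_y$ its hitting time of $-y$. The labels are
$$Z_s=Z^0_s+\sqrt3\,B_{-\underline X_s},$$
where $Z^0$ is the head of the Brownian snake driven by $X-\underline X$, and $B$ is an independent Brownian bridge of duration $L$.

A *chain* is a finite sequence of times, consecutive terms $s,t$ being related by one of three moves.

- A *tree move* is allowed when $X_s=X_t=\min_{[s\wedge t,s\vee t]}X$. It costs nothing, and it preserves the label.
- A *label move* costs $\tilde d(s,t)=Z_s+Z_t-2\min_{[s\wedge t,s\vee t]}Z$.
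- A *wrapping move* has the same cost formula, with the minimum taken over $[0,s\wedge t]\cup[s\vee t,A]$.

The infimum of the costs of chains is a pseudo-metric $d$ on $[0,A]$. The Brownian disk $\mathbf D$ is the quotient space. We write $\mathbf p$ for the projection and $\beta(y)=\mathbf p(T_y)$.

For the *free* disk, $X$ is a Brownian motion stopped at $T_L$, and the law is reweighted by $L^2/T_L$. In all cases, the law of $(\mathbf D,d,\beta(y+\cdot))$ does not depend on $y$, because the encoding is invariant under cyclic shifts.

We use the following facts. The first three hold almost surely; see [BM, Section 5.1] and [Be1, Be2].

**(F1)** $\mathbf D$ is a geodesic space homeomorphic to the closed disk, and $\beta$ is a homeomorphism from $\mathbb R/L\mathbb Z$ onto its boundary. The Hausdorff dimensions of $\mathbf D$ and $\partial\mathbf D$ are $4$ and $2$.

**(F2)** For every $s$, there is a geodesic $\Phi_s$ from $\mathbf p(s)$ to the point of minimal label which can meet $\partial\mathbf D$ only at $\mathbf p(s)$. It contains $\mathbf p(u)$ whenever $Z_u$ is the minimum of $Z$ between $s$ and $u$.

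(In [BM], this geodesic is written using times that precede $s$ in cyclic order. A time $u$ as above is linked at no cost to the last such time with the same label.)

**(F3)** The pairs of points joined by a geodesic that avoids $\partial\mathbf D$ are dense in $\mathbf D^2$.

**(F4)** For the free disk of perimeter $1$, the process $d(\beta(0),\beta(y))$, $0\le y\le1$, is $\sqrt3$ times a five-dimensional Bessel bridge from $0$ to $0$ [LG2, Theorem 15].

The *line model* is defined in the same way, with $X$ and $B$ replaced by unconditioned Brownian motions. Let $\mathcal F_{[a,b]}$ be generated by the increments of $(X,Z)$ over $[T_a,T_b]$. By the strong Markov property, these pieces are independent for intervals with disjoint interiors, and the law of a piece depends only on $b-a$. Concatenating a two-sided sequence of independent pieces, we may let the level $y$ range over $\mathbb R$.

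We shall often use the following comparison. For $y<L$, the law of a disk on $\mathcal F_{[0,y]}$ is absolutely continuous with respect to the line model [BM, Proposition 9]. For the free disk, the two laws are equivalent.

### 2.2 Slices

In either model, and for $s,t\in[T_a,T_b]$, let $\delta_{a,b}(s,t)$ be the infimum of the costs of chains that stay in $[T_a,T_b]$ and make no wrapping move. The two *sides* of this slice are
$$\Gamma^-=\Big\{s\in[T_a,T_b]:Z_s=\min_{[T_a,s]}Z\Big\},\qquad \Gamma^+=\Big\{s\in[T_a,T_b]:Z_s=\min_{[s,T_b]}Z\Big\}.$$

**Lemma 7.** *Fix $a'<a<b<b'$. Almost surely, $\delta_{a,b}$ is the restriction of $\delta_{a',b'}$. Moreover, for $t\in[T_a,T_b]$, we have*
$$\delta_{a',b'}(u,t)\ge\delta_{a,b}(\Gamma^-,t)\quad\text{if }u\le T_a,\qquad \delta_{a',b'}(u,t)\ge\delta_{a,b}(\Gamma^+,t)\quad\text{if }u\ge T_b .$$

*Proof.* Put $I=[T_a,T_b]$ and $m=\min_IZ$. We define a retraction $R$ onto $I$.

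- On $I$, the map $R$ is the identity.
- For $u<T_a$, $R(u)$ is the first time in $I$ with label $(Z_u\wedge Z_{T_a})\vee m$. It belongs to $\Gamma^-$.
- For $u>T_b$, $R(u)$ is the last time in $I$ with label $(Z_u\wedge Z_{T_b})\vee m$. It belongs to $\Gamma^+$.

It suffices to show that applying $R$ to a chain does not increase its cost.

We have $X>-a$ before $T_a$, and almost surely $X$ goes below $-b$ immediately after $T_b$. A tree move therefore stays in $I$, or on one side of $I$. In the second case, its two ends have the same label, hence the same image.

Consider a label move between $u$ and $v$, not both in $I$. Let $h,h'$ be the labels of $R(u),R(v)$. Up to symmetry, there are three cases.

If $u,v<T_a$, the new cost is $|h-h'|\le|Z_u-Z_v|\le\tilde d(u,v)$.

If $u<T_a$ and $v\in I$, put $m_v=\min_{[T_a,v]}Z$, which lies in $[m,Z_{T_a}]$. The new cost is
$$Z_v-m_v+|h-m_v|\le Z_v-m_v+|Z_u-m_v|\le\tilde d(u,v).$$

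If $u<T_a$ and $v>T_b$, the new cost is
$$(h-m)+(h'-m)\le(Z_u-m)^++(Z_v-m)^+\le\tilde d(u,v).\qquad\square$$

We may therefore define $\delta(y,z)=\delta_{a,b}(T_y,T_z)$, using any rational $a,b$ with $a<y,z<b$. In a disk, this makes sense for $y,z\in(0,L)$, and it equals $\delta_{0,L}(T_y,T_z)$.

**Lemma 8.** *In a disk, $d(\beta(y),\beta(z))\le\delta(y,z)$. Almost surely, for every compact $I\subset(0,L)$, equality holds for all sufficiently close $y,z\in I$.*

*Proof.* The inequality is clear. Consider a chain started at $T_y$ that makes a wrapping move from $s$ to $t$.

If $s\le t$, this move costs at least $Z_s-\min_{[0,s]}Z$. This is the cost of a label move from $s$ to a time where that minimum is attained, and such a time projects into $\Phi_0$. If $s>t$, the same holds with $[s,A]$ and $\Phi_A$.

So the chain costs at least $d(\beta(y),\Phi_0\cup\Phi_A)$. By (F2), this quantity is bounded below for $y\in I$. When $y$ and $z$ are close, nearly optimal chains therefore make no wrapping move. $\square$

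### 2.3 The boundary metric of the line model

**Proposition 9.** *In the line model, the following statements hold.*

*(i) $\delta$ is a continuous metric on $\mathbb R$, and its restriction to an interval $I$ is $\mathcal F_I$-measurable. Its law is translation invariant, and $\delta(r\,\cdot,r\,\cdot)$ has the law of $\sqrt r\,\delta$.*

*(ii) For fixed $a<b$, there is an $\mathcal F_{[a,b]}$-measurable continuous function $w^-$ on $[a,b]$, positive on $(a,b]$, such that*
$$\delta(y,z)\ge w^-(z)\qquad\text{whenever }y\le a\le z\le b.$$
*There is a function $w^+$ with the symmetric property at $b$. Both transform like $\delta$ under translations and scaling.*

*(iii) The $\delta$-diameter of $[0,1]$ has finite moments of all orders. For both signs,*
$$\mathbb P\big(\delta(0,\pm[1,\infty))\le\varepsilon\big)\le C\varepsilon^3. \tag{1}$$

*(iv) Fix $z\in\mathbb R$ and $\alpha>1/2$. Almost surely, $\delta(s,t)/(t-s)^\alpha$ is bounded away from $0$ over the intervals $[s,t]\ni z$ contained in any bounded set.*

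*Proof.* (i) Measurability follows from Lemma 7, and the invariances follow from those of $(X,Z)$. In a free disk, $\delta$ is a continuous metric by Lemma 8 and (F1). This property passes to the line model by equivalence of the laws and stationarity.

(ii) Set $w^\pm(z)=\delta_{a,b}(\Gamma^\pm,T_z)$. These functions are 1-Lipschitz for $\delta$, and Lemma 7 gives the lower bounds on $\delta$. In a free disk with $0<a<b<L$, property (F2) gives
$$w^-(z)\ge d(\Phi_{T_a},\beta(z))>0\qquad\text{for }z\in(a,b],$$
and likewise for $w^+$. Positivity passes to the line model as in (i).

(iii) We first show that each of the processes $\delta(0,\pm t)$, $t\ge0$, is $\sqrt3$ times a five-dimensional Bessel process. In the free disk of perimeter $1$, consider
$$t\mapsto r^{-1/2}\,\delta\big(\tfrac12,\tfrac12\pm rt\big)$$
on a bounded time interval. By Lemma 8 and (F4), it converges in law to $\sqrt3$ times that Bessel process as $r\to0$.

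On the other hand, $\bigcap_r\mathcal F_{[1/2-r,1/2+r]}$ is trivial in the line model, by Kolmogorov's zero-one law. By backward martingale convergence, the density of the disk law on $\mathcal F_{[1/2-r,1/2+r]}$ tends to $1$ in $L^1$. In the line model, the law of the displayed process does not depend on $r$. This identifies that law.

It follows that $\mathbb E[\delta(y,z)^p]=C_p|y-z|^{p/2}$ for every $p>0$. Kolmogorov's chaining argument then gives the moments of the diameter.

A five-dimensional Bessel process $Y$ started at $x$ reaches $\varepsilon<x$ with probability $(\varepsilon/x)^3$. Started at $0$, it satisfies $\mathbb E[Y_1^{-3}]<\infty$. This gives (1).

(iv) For $\varepsilon<1$, divide $[0,1]$ into $\lceil\varepsilon^{-2}\rceil$ equal intervals $I$, with right endpoints $y_I$. If $\delta([0,1],[2,\infty))\le\varepsilon$, then for one of these intervals,
$$\delta(y_I,[y_I+1,\infty))\le\varepsilon+\operatorname{diam}_\delta I .$$
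The two sides are independent by (i). By (iii), each such event has probability at most $C\,\mathbb E[(\varepsilon+\operatorname{diam}_\delta I)^3]\le C'\varepsilon^3$. Therefore
$$\mathbb P\big(\delta([0,1],[2,\infty))\le\varepsilon\big)\le C''\varepsilon. \tag{2}$$

Let $r=2^{-j}$. If $z\in[s,t]$ and $4r\le t-s<8r$, then $s$ lies in one of eight fixed intervals of length $r$. Moreover, $t$ is at distance at least $r$ to the right of that interval. By (2) and scaling, the probability that some such pair has $\delta(s,t)\le r^\alpha$ is $O(r^{\alpha-1/2})$.

The Borel–Cantelli lemma now handles short intervals. The others are handled by (i) and compactness. $\square$

## 3 Proof of Theorem 1

A *chord* is a pair of boundary points $\beta_f(s),\beta_f(t)$ of one disk. Its *cost* is their $d_f$-distance. Its *span* is the length of the shorter arc between $s$ and $t$, and its *shadow* is the image of this arc under $\varphi_f$.

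For $x,y\in G$, the quantity $D^*(x,y)$ is the infimum of the total costs of finite sequences of chords leading from $x$ to $y$. The shadows of such a sequence cover a simple path of $G$ from $x$ to $y$. There are only finitely many such paths.

The next lemma will also be used in Section 5.

**Lemma 10.** *Let $D$ be a continuous pseudo-metric on $G$. Let $\mu\le\lambda$ be a measure with $(\lambda-\mu)(G)\le\eta<\min_e\ell_e/4$. Let $h$ be continuous and increasing, with $h(0)=0$. Suppose that, whenever $D(x,y)$ is small enough, some path $P$ of $G$ from $x$ to $y$ satisfies*
$$\mu(P)\le h(D(x,y)). \tag{3}$$

*(i) If $D(x,y)=0$, then $x$ and $y$ are joined by a path of $G$ of length at most $\eta$.*

*(ii) If $D$ is a metric, then $\mu$ is bounded by the Hausdorff measure of $D$ with gauge $h$.*

*Proof.* Part (i) is immediate.

For (ii), fix a compact interval in the interior of an edge $e$. Let $Y$ be a subset of it with small $D$-diameter, and let $x,y\in Y$. Then $|x-y|\le\ell_e/2$.

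A path from $x$ to $y$ contains either $[x,y]$ or $e\setminus[x,y]$. The second set has $\mu$-measure at least $\ell_e/4$, which is incompatible with (3). So $\mu([x,y])\le h(\operatorname{diam}_DY)$, and hence $\mu(Y)\le h(\operatorname{diam}_DY)$. The mass distribution principle concludes the proof. $\square$

*Proof of Theorem 1.* Fix $\alpha\in(1/2,1)$. For a boundary parameter $z$ of the face $f$, let $m_f(z)$ be the infimum of
$$\frac{\text{cost}}{\text{span}^{\alpha}}$$
over the chords of $\mathbf D_f$ whose arc contains $z$.

For each fixed $z\in(0,L_f)$, we have $m_f(z)>0$ almost surely. For short arcs, this follows from Proposition 9(iv), absolute continuity and Lemma 8. For the other arcs, it follows from (F1).

Let $G_\varepsilon$ be the set of points of $G$ all of whose preimages $(f,z)$ satisfy $m_f(z)\ge\varepsilon$. There are finitely many preimages, so Fubini's theorem gives $\lambda(G\setminus G_\varepsilon)\to0$ almost surely as $\varepsilon\to0$. This step uses only the marginal laws of the disks.

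Let $\mu$ be the restriction of $\lambda$ to $G_\varepsilon$. Every chord satisfies
$$\mu(\text{shadow})\le(\text{cost}/\varepsilon)^{1/\alpha}.$$
Indeed, either the shadow misses $G_\varepsilon$, or the span is bounded by the right-hand side. Summing along a sequence of chords, and using $1/\alpha>1$, gives (3) for $D^*$ with $h(t)=(t/\varepsilon)^{1/\alpha}$.

The pseudo-metric $D^*$ is continuous, because it is bounded by $d_f$ on each disk. Lemma 10(i), with $\varepsilon\to0$, shows that it separates the points of $G$.

If $x$ is an interior point of $\mathbf D_f$, then
$$D^*(x,y)\ge\min\big(d_f(x,y),\,d_f(x,\partial\mathbf D_f)\big), \tag{4}$$
where the first term is omitted unless $y$ is an interior point of $\mathbf D_f$. So $D^*$ is a metric on $\mathbf K$, and it satisfies property (a) of Theorem 2.

A continuous metric on a compact space induces its topology. A gluing of length spaces is a length space, and a compact length space is geodesic [BBI].

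By Lemma 10(ii), the dimension of $G$ is at least $1/\alpha$, and we may let $\alpha\downarrow1/2$. The other bounds on the dimensions follow from (F1), property (a), and the fact that the projections are 1-Lipschitz. $\square$

A path of finite length has zero $1/\alpha$-dimensional Hausdorff measure. Lemma 10(ii), with $\varepsilon\to0$, therefore also shows that $D^*$ satisfies property (b) of Theorem 2.

*Proof of Proposition 3.* Suppose that $\chi$ is $\alpha$-Hölder with $1/2<\alpha<1$. Let $\lambda$ be the boundary length of the first disk. A chord of the second disk with span $r$ has a shadow of $\lambda$-measure at most $Cr^\alpha$.

Since $\chi$ is deterministic, Fubini's theorem again gives $\lambda(G\setminus G_\varepsilon)\to0$. Every chord now satisfies $\mu(\text{shadow})\le C\,\text{cost}/\varepsilon$, and the preceding proof of the topological statement applies.

Now let $\alpha<1/2$. Choose self-similar Cantor sets $C_j$ of dimension $\alpha$, such that every open subinterval of $[0,1]$ contains one of them. Their natural probability measures satisfy $\mu_j(I)\le c_j|I|^\alpha$. For each $J$, cover $C_1\cup\dots\cup C_J$ by $N_J$ disjoint intervals with $\sum|I|^{1/2}\le1/J$.

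Choose positive weights $\omega_j$ with sum $1$, decreasing so fast that
$$\sum_j\omega_jc_j<\infty,\qquad (N_J+1)\sum_{j>J}\omega_j\le J^{-2}\quad\text{for all }J.$$
Then $\chi(s)=\sum_j\omega_j\mu_j([0,s])$ is an $\alpha$-Hölder homeomorphism. By the Cauchy–Schwarz inequality, the complementary intervals of the $J$-th cover satisfy $\sum|\chi(I)|^{1/2}\le1/J$.

Travel between two fixed points of the seam, using the second disk across the covering intervals and the first disk across the complementary ones. By (F4), the expected cost is $O(1/J)$. The glued distance between the two points thus vanishes almost surely. By continuity, the whole seam collapses. $\square$

## 4 Identification of the glued metric

### 4.1 Good scales at every point

Let $\delta_1,\dots,\delta_k$ be independent copies of the metric of the line model, each possibly reflected by $y\mapsto-y$. The statements of Proposition 9 hold for reflected copies too. Write
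$$\Delta(I)=\max_i\operatorname{diam}_{\delta_i}I .$$

**Proposition 11.** *There is a constant $C_k$ such that, almost surely, every $x\in\mathbb R$ is an interior point of arbitrarily short compact intervals $J$ with the following property.*

*Let $(i_p,y_p,z_p)_p$ be a countable family with $y_p\in J$ for all $p$. If the intervals with endpoints $y_p,z_p$ cover almost all of one component of $J\setminus\{x\}$, then*
$$\sum_p\delta_{i_p}(y_p,z_p)\ge\Delta(J)/C_k .$$

*Proof.* Put $r_j=2^{-j}$ for $j\in\mathbb Z$, and fix a large $n$. We examine the scales $j\in\{1,\dots,n\}$ around the origin. Three constants $H$, $m_0$ and $\varepsilon$ will be chosen, in this order, independently of $n$.

**Step 1: large diameters.** Call $j$ *wide* if $\Delta([-r_j,r_j])>H\sqrt{r_j}$. Set
$$U_l=\frac{\Delta([-r_l,-r_{l+1}])+\Delta([r_{l+1},r_l])}{\sqrt{r_l}}\quad(l<n),\qquad U_n=\frac{\Delta([-r_n,r_n])}{\sqrt{r_n}} .$$
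These variables are independent, and their moments are bounded uniformly in $l$ and $n$.

We have $\Delta([-r_j,r_j])\le\sum_{l=j}^n\sqrt{r_l}\,U_l$ and $\sum_{i\ge0}2^{-i/4}<7$. If $j$ is wide, it follows that $7U_l>H2^{(l-j)/4}$ for some $l\ge j$. The number of wide scales is therefore at most $\sum_lN_l$, where
$$N_l=\#\{i\ge0:7U_l>H2^{i/4}\}.$$
Choose $H$ so large that
$$\mathbb E[2^{60N_l}]\le1+2^{60}\,\mathbb E[(7U_l/H)^{240}]\le2 .$$
Markov's inequality gives
$$\mathbb P(\text{at least }n/20\text{ scales are wide})\le2^{-2n}. \tag{5}$$

**Step 2: cheap long jumps.** For $m\ge1$, let $E_{j,m}$ be the event that, for some $i$ and one of the two signs,
$$\delta_i\big(\pm r_j,\ \pm[r_{j-m},r_{j-m-1}]\big)\le2H\sqrt{r_j}.$$
By (1), we have $\mathbb P(E_{j,m})\le C_H2^{-3m/2}$. This event depends only on the two intervals $\pm[r_j,r_{j-m-1}]$.

A *ladder* is a finite sequence of pairs $(j_p,m_p)$ such that
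$$1\le j_p\le n,\qquad m_p\ge m_0,\qquad j_{p+1}\le j_p-m_p-1,$$
and such that all the events $E_{j_p,m_p}$ occur. Its *weight* is $\sum_p(m_p+1)$.

For a given sequence, these events concern intervals with disjoint interiors, so they are independent. Summing over all sequences, we get
$$\mathbb P\big(\text{some ladder has weight}\ge\tfrac{17}{20}n\big)\le2^{-\frac54\cdot\frac{17}{20}n}\Big(1+\sum_{m\ge m_0}C_H2^{-\frac32m+\frac54(m+1)}\Big)^n .$$
The series converges. Choose $m_0\ge1$ so large that the bracket is at most $2^{1/100}$. Then
$$\mathbb P\big(\text{some ladder has weight}\ge\tfrac{17}{20}n\big)\le2^{-1.05\,n}. \tag{6}$$

**Step 3: cheap covers.** Put $\Lambda=2^{m_0}$ and $r=r_j$. Let $w_i^-$ be the function given by Proposition 9(ii) for $\delta_i$ on $[r/4,\Lambda r]$. For $v\in[r/2,r]$, define
$$g(v)=\inf\Big\{\frac{\delta_i(y,z)}{z-y}:\ i\le k,\ \ r/4\le y\le v\le z\le\Lambda r,\ \ y<z\Big\},$$
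and set
$$V_j^+=\min\Big(\min_i\inf_{[r/2,\Lambda r]}w_i^-,\ \int_{r/2}^rg(v)\,dv\Big).$$
By Proposition 9(ii) and (iv), $V_j^+>0$ almost surely. It depends only on the interval $[r/4,\Lambda r]$, and the law of $V_j^+/\sqrt{r_j}$ does not depend on $j$.

Suppose that intervals $[y_p,z_p]\subset[-\Lambda r,\Lambda r]$ cover almost all of $[r/2,r]$. Then
$$\sum_p\delta_{i_p}(y_p,z_p)\ge V_j^+ . \tag{7}$$
To see this, discard the intervals that miss $[r/2,r]$. If a remaining interval has $y_p<r/4$, use $w_{i_p}^-$. Otherwise, each term is at least the integral of $g$ over $[y_p,z_p]\cap[r/2,r]$.

Define $V_j^-$ symmetrically, and call $j$ *weak* if $\min(V_j^+,V_j^-)<\varepsilon\sqrt{r_j}$. The probability $\pi$ of this event tends to $0$ with $\varepsilon$. Within each residue class of $j$ modulo $m_0+2$, these events are independent. By Hölder's inequality,
$$\mathbb E\big[2^{60\,\#\{\text{weak scales}\}}\big]\le\big(1+\pi\,2^{60(m_0+2)}\big)^n .$$
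Choose $\varepsilon\le H$ so small that the right-hand side is at most $2^n$. Then
$$\mathbb P(\text{at least }n/20\text{ scales are weak})\le2^{-2n}. \tag{8}$$

**Step 4: conclusion.** Suppose that none of the events in (5), (6) and (8) occurs. We claim that some scale $j>n/20$ is *good*: it is neither wide nor weak, and no event $E_{j,m}$ with $m\ge m_0$ occurs.

If not, start from $j=n$ and proceed as follows while $j>n/20$. If $j$ is wide or weak, move to $j-1$. Otherwise, choose $m\ge m_0$ such that $E_{j,m}$ occurs, record $(j,m)$, and move to $j-m-1$.

The total descent is at least $19n/20$, and fewer than $n/10$ steps are of the first kind. The recorded pairs form a ladder of weight at least $17n/20$, which is a contradiction.

A bounded interval contains $O(2^n)$ points of $2^{-n}\mathbb Z$. By translation invariance and the Borel–Cantelli lemma, almost surely, for all large $n$, each of these points has a good scale $j>n/20$.

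Given $x$, choose such a point $u$ with $|x-u|\le2^{-n-1}$, and let $r=r_j$ be a good scale around $u$. Translate $u$ to $0$ and set $J=[-r,r]$. Then $|x|\le r/2$ and $\Delta(J)\le H\sqrt r$. Consider a family as in the statement.

Suppose that some $|z_p|>\Lambda r$. Then $z_p\in\pm[r_{j-m},r_{j-m-1}]$ for some $m\ge m_0$. Since $E_{j,m}$ fails,
$$\delta_{i_p}(y_p,z_p)\ge\delta_{i_p}(\pm r,z_p)-\Delta(J)\ge H\sqrt r .$$
Otherwise, (7) or its mirror image applies, and the sum is at least $\varepsilon\sqrt r$. The proposition follows with $C_k=H/\varepsilon$. $\square$

We transfer this result to the complex. Let $I$ be a compact interval in the interior of an edge that the faces traverse $k$ times. Its preimages are $k$ disjoint intervals, each inside some $(0,L_f)$. They define $k$ metrics $\delta_1,\dots,\delta_k$ on $I$.

Replace the independent disks by independent line models. The $k$ metrics then become independent, even when several of them come from the same face. By absolute continuity, Proposition 11 holds for the disks, for $x$ in the interior of $I$ and for families with endpoints in $I$.

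We work on the event that this is true for a countable family of intervals $I$ whose interiors cover the open edges.

### 4.2 Proof of Theorem 2

We saw in Section 3 that $D^*$ satisfies (a) and (b). Let $D$ be any length metric as in the statement.

By (a), a path in the interior of $\mathbf D_f$ has the same length for $D$ as for $d_f$. By (F3) and continuity, $D\le d_f$ on each disk. Hence $D\le D^*$.

For the converse, let $\gamma:[0,\tau]\to\mathbf K$ be a unit speed $D$-geodesic. Put
$$\mathcal T=\{t:\gamma(t)\in G\},\qquad \sigma(t,t')=\operatorname{Leb}([t,t']\setminus\mathcal T).$$
We shall prove that
$$D^*(\gamma(0),\gamma(\tau))\le\sigma(0,\tau). \tag{9}$$
Since $\sigma(0,\tau)\le\tau=D(\gamma(0),\gamma(\tau))$, this gives both $D=D^*$ and $\operatorname{Leb}(\mathcal T)=0$.

On a component of $[0,\tau]\setminus\mathcal T$, the path stays in the interior of one disk. By (a), it is 1-Lipschitz for the metric of that disk, so it extends to the closure of the component as a path in the disk. The $D^*$-distance between its ends is at most its duration.

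We may therefore assume that $0,\tau\in\mathcal T$. Each component, or *excursion*, then defines a chord whose cost is at most its duration.

Let $C$ be $1$ plus the largest of the constants $C_k$ associated with the edges.

**Claim.** *Let $t<t_1$ be in $\mathcal T$, and suppose that $x=\gamma(t)$ is not a vertex. There is $t'\in\mathcal T\cap(t,t_1]$ such that $D^*(\gamma(t),\gamma(t'))\le C\sigma(t,t')$.*

*Proof.* If an excursion starts at $t$, take its end for $t'$.

Otherwise, $\mathcal T$ accumulates at $t$ from the right. Let $J$ be a short interval around $x$ given by Proposition 11, and let $t'$ be the first time of $\mathcal T$ after $t$ at which $\gamma$ is outside the interior of $J$. Since $\gamma$ is continuous and injective, $t'>t$, and $t'\downarrow t$ as $J$ shrinks. In particular, we may assume that $t'\le t_1$.

The excursions in $[t,t']$ start in $J$. Their chords have small costs, hence small spans by (F1). When $J$ is short enough, each chord therefore lies in a single traversal of the interval $I$ around $x$. By Lemma 8, its cost is of the form $\delta_{i_p}(y_p,z_p)$, with $y_p\in J$.

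Replace each excursion by the linear interpolation between its endpoints in $I$. This gives a continuous path in $I$ from $x$ to the complement of the interior of $J$. The path covers one component of $J\setminus\{x\}$.

By (b), the set $\gamma(\mathcal T)$ is $\lambda$-negligible. So the shadows of the chords cover almost all of that component, and Proposition 11 gives
$$\operatorname{diam}_{D^*}J\le\Delta(J)\le(C-1)\,\sigma(t,t').$$
Finally, $\gamma(t')$ either belongs to $J$, or is the end of an excursion in $[t,t']$ that starts in $J$. The claim follows. $\square$

We deduce that
$$D^*(\gamma(t_0),\gamma(t_1))\le C\sigma(t_0,t_1)\qquad\text{for all }t_0<t_1\text{ in }\mathcal T. \tag{10}$$
Suppose first that $\gamma([t_0,t_1])$ contains no vertex. The times $t\in\mathcal T\cap[t_0,t_1]$ such that $D^*(\gamma(t_0),\gamma(t))\le C\sigma(t_0,t)$ form a closed set. By the claim, its maximum is $t_1$.

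In general, $\gamma$ visits each vertex at most once. On each side, the time of such a visit is either an end of an excursion or a limit of other times of $\mathcal T$. So (10) follows from the continuity of $D^*$ and the triangle inequality.

It remains to remove the constant $C$. Given $\eta>0$, choose finitely many excursions with total duration at least $\sigma(0,\tau)-\eta$. Bound the $D^*$-distance across each of them by its duration, and use (10) on the remaining intervals. This gives
$$D^*(\gamma(0),\gamma(\tau))\le\sigma(0,\tau)+C\eta,$$
and (9) follows. $\square$

## 5 Proof of Theorem 4

We show that every subsequential limit of the discrete metrics satisfies the conditions of Theorem 2. We use the words chord, span and shadow in the discrete setting as well. The cost of a discrete chord is its distance in $M_f^n$, divided by $c\sqrt n$.

### 5.1 Microscopic shortcuts

A boundary edge of $M_f^n$ is *$(N,\rho)$-bad* if it lies on an arc of $m'\le\rho n$ edges whose endpoints form a chord of cost less than $Nm'/n$.

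**Lemma 12.** *There is a constant $C$ such that, for every $N\ge1$, all small $\rho$ and all large $n$, each boundary edge is $(N,\rho)$-bad with probability at most $CN\sqrt\rho$.*

*Proof.* The boundary is simple, so distinct boundary vertices are at distance at least $1$. For large $n$, this excludes $m'<4$.

Suppose that $4m\le m'<8m$, where $m$ is a power of $2$. The first endpoint of the arc lies in one of eight fixed arcs $S$ with $m$ edges. The second lies in the arc $T$ of vertices at boundary distance at least $m$ from $S$. We then have
$$d_{M_f^n}(S,T)\le r,\qquad\text{where } r=8cNm/\sqrt n .$$
This is impossible if $r<1$. If $r\ge1$, assumption (B) bounds its probability by a constant times $N\sqrt{m/n}$. Summing over dyadic $m\le\rho n$ proves the lemma. $\square$

For each integer $N\ge1$, let $b_n(N)$ be the total $\lambda$-length of the edges of $G_n$ that have an $(N,\rho_N)$-bad preimage. By Lemma 12, we can choose $\rho_N>0$ so that
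$$\limsup_n\mathbb E[b_n(N)]\le2^{-N}.$$

From any subsequence, extract a further one along which the maps and all the variables $b_n(N)$ converge jointly in law. By Skorokhod's theorem, we may assume that the convergence is almost sure. The limiting disks are independent. The limits $b(N)$ satisfy $\mathbb E[b(N)]\le2^{-N}$, so $b(N)\to0$ almost surely.

From now on, we fix a realization.

### 5.2 Subsequential limits

Use the correspondences in (A) to define maps $\psi_n$ from $\mathbf K$ to the vertices of $K_n$. On $G$, we take $\psi_n(x)$ to be a nearest vertex of $G_n$. Since the curves $\beta_f$ are uniformly continuous, this choice changes the distortions by $o(1)$. Set
$$D_n(x,y)=\frac{d_{K_n}(\psi_n(x),\psi_n(y))}{c\sqrt n}.$$

The image of $\psi_n$ is $o(1)$-dense in the rescaled complex, and $D_n\le d_f+o(1)$ uniformly on each disk. So every subsequence has a further subsequence along which $D_n$ converges uniformly to a continuous pseudo-metric $D\le D^*$.

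The associated metric space is a Gromov–Hausdorff limit of rescaled graphs, so it is a length space. A path can leave $M_f^n$ only through its boundary. Hence $D$ satisfies (4), and therefore property (a).

It now suffices to show that $D$ separates the points of $G$ and satisfies (b). Indeed, $D$ is then a continuous metric on $\mathbf K$, and Theorem 2 gives $D=D^*$.

### 5.3 Identification of the limit

Fix a large $N$. Let $\mu_n$ be the restriction of $\lambda$ to the edges of $G_n$ that have no $(N,\rho_N)$-bad preimage. After a further extraction, $\mu_n$ converges weakly to a measure $\mu\le\lambda$ with $(\lambda-\mu)(G)=b(N)$.

For large $n$, every edge of $G_n$ has $\lambda$-length at most $2/n$. So every chord with span at most $\rho_Nn$ satisfies
$$\mu_n(\text{shadow})\le\frac2N\,\text{cost}. \tag{11}$$
By (A) and the injectivity of the curves $\beta_f$, there is $\theta>0$ such that, for large $n$, all other chords cost at least $\theta$.

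Let $x,y\in G$ satisfy $D(x,y)<\theta$. Cut a geodesic of $K_n$ from $\psi_n(x)$ to $\psi_n(y)$ at its visits to $G_n$. Each piece lies in one map and defines a chord of cost less than $\theta$. By (11), the shadows cover a path from $\psi_n(x)$ to $\psi_n(y)$ with $\mu_n$-measure at most $2D_n(x,y)/N$.

There are finitely many simple paths from $x$ to $y$, and $\mu_n\le\lambda$. We may therefore pass to the limit and obtain (3) for $D$, with $h(t)=2t/N$ and $\eta=b(N)$.

Letting $N\to\infty$ in Lemma 10(i) shows that $D$ separates the points of $G$. By Lemma 10(ii), a path $\gamma$ of finite $D$-length satisfies
$$\lambda(\gamma\cap G)\le b(N)+\frac2N\operatorname{length}_D(\gamma).$$
The right-hand side tends to $0$ as $N\to\infty$, which proves (b).

Every subsequential limit of $D_n$ is thus $D^*$, and Theorem 4 follows. $\square$

## 6 Boltzmann maps

We prove Theorem 5. A collar changes distances by at most $2$, and it creates no shortcut between boundary corners. It therefore suffices to verify (A) and (B) for family 3 without the collar, with boundary corners in place of boundary vertices.

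### 6.1 Convergence of one disk

For families 1 and 2, assumption (A) is [AlHS, Theorem 1.1] and [GM3, Theorem 1.4], together with the scaling property of free disks.

For family 3, the convergence of the metric spaces is [BM, Theorem 8]. Its proof also gives the convergence of the boundary curve, as we now explain.

Condition on the number of vertices. In [BM, Section 8.1], a map of perimeter $2l$ is built from a forest of $l$ labeled mobiles, with roots $\varrho_1,\dots,\varrho_l$. It is proved there that the rescaled contour process, count of explored trees, labels and distances converge jointly to
$$(X-\underline X,\ -\underline X,\ Z,\ d).$$
Suppose that $i/l\to y/L$. Any limit $t$ of the rescaled visiting times of $\varrho_i$ satisfies $X_t=\underline X_t=-y$. Hence $\mathbf p(t)=\beta(y)$.

In the Bouttier–Di Francesco–Guitter construction, the boundary goes from $\varrho_i$ to $\varrho_{i+1}$ in
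$$\operatorname{label}(\varrho_{i+1})-\operatorname{label}(\varrho_i)+2$$
steps. The labels converge uniformly, on the scale $\sqrt l$, to a continuous function. These numbers of steps are therefore uniformly $o(\sqrt l)$, and $\varrho_i$ has boundary position $2i+O(\sqrt l)$, in probability. This gives the uniform convergence of the boundary curve to $\beta$.

The final uniform re-rooting does not affect the limit, by cyclic invariance. Integrating over the number of vertices, as in [BM, Section 8.3], proves (A).

### 6.2 The gap estimate

Let $W(p)$ be the total weight of the maps of perimeter $p$. We use two standard facts; see [AC] for families 1 and 2, and [Cu] for family 3.

The first is that, for some $\kappa>0$,
$$W(p)\asymp\kappa^pp^{-5/2} \tag{12}$$
over the possible positive perimeters.

The second is the Markov property of peeling. A peeling step selects an edge of an unexplored hole, using only the information already revealed. In families 1 and 2, it reveals the adjacent face and the position of its vertices. In family 3, it reveals either a new face or an identification of the edge with another edge of the hole. Given the revealed part, the holes are filled with independent Boltzmann maps of the appropriate perimeters.

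Say that two boundary corners *touch* if their vertices are incident to a common inner face (families 1 and 2), or if their vertices coincide (family 3).

**Lemma 13.** *Two given corners at boundary distance $m$, where $1\le m\le p/2$, touch with probability at most $Cm^{-5/2}$, uniformly in $p$.*

*Proof.* In family 3, splitting the common vertex gives two maps of perimeters $m$ and $p-m$. The probability is at most $W(m)W(p-m)/W(p)$, and (12) applies.

In families 1 and 2, draw a diagonal between the two vertices inside the common face. It divides the contour of that face into walks of lengths $a,b\ge1$, where $a+b$ is $3$ or $4$.

Cut the map along the diagonal. In each piece, subdivide the diagonal so as to restore the original face degree. This gives two maps of the same family, with perimeters $m+b$ and $p-m+a$, and with one more face in total. Given $a$, the operation is injective. The probability is therefore at most
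$$C\sum_{a,b}\frac{W(m+b)\,W(p-m+a)}{W(p)},$$
and (12) applies again. $\square$

*Proof of* (B). We explore the map in layers, starting with $\mathfrak m_0$ equal to the whole map and $S_0=S$. At stage $j$, the unexplored map $\mathfrak m_j$ is a Boltzmann map. Its boundary consists of an arc $S_j$ of corners and a complementary arc $\Pi_j$ of original boundary edges, which contains $T$.

To explore a layer, peel edges incident to vertices of $S_j$ for as long as possible. After each step, fill in the holes whose boundary does not contain $T$. Stop the whole exploration if $T$ ceases to lie along a single hole.

If the layer is completed, let $\mathfrak m_{j+1}$ be the map in the remaining hole. Let $\Pi_{j+1}$ be the maximal sub-arc of $\Pi_j$ that contains $T$ and lies along this hole. Let $S_{j+1}$ be the complementary arc, including its two end corners.

No vertex of $S_j$ belongs to $\mathfrak m_{j+1}$, and this map is attached to the rest of $\mathfrak m_j$ only at vertices of $S_{j+1}$. Hence
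$$d_{\mathfrak m_j}(S_j,T)\ge1+d_{\mathfrak m_{j+1}}(S_{j+1},T). \tag{13}$$

The *depth* of a corner of $\Pi_j$ is its distance along $\Pi_j$ to the nearer end. Define
$$Y_j=m\wedge\big(1+\text{the largest depth of a corner of }\Pi_j\text{ touching }S_j\big),$$
where the two ends count as touching. Set $Y_j=0$ if the exploration has already stopped.

By Lemma 13, a corner of depth $h\ge1$ touches $S_j$ with conditional probability at most
$$2C\sum_{i\ge h}i^{-5/2}\le C'h^{-3/2}.$$
There are at most two corners of each depth. Given the preceding layers, the event $\{Y_j>y\}$ therefore has probability $O(y^{-1/2})$. Thus
$$\mathbb E[Y_j]\le C''\sqrt m . \tag{14}$$

Suppose that $Y_j<m$, and that the sub-arc of $\Pi_j$ formed by the corners of depth at least $Y_j$ contains $T$. This sub-arc survives the layer. Indeed, in families 1 and 2, every face revealed by a peeling step is incident to $S_j$, so it does not meet the sub-arc. In family 3, every peeled edge is incident to $S_j$, so no edge of the sub-arc is peeled or identified with a peeled edge.

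Each of the two gaps between $S_j$ and $T$ thus loses at most $Y_j$ edges in layer $j$. Initially, both gaps have at least $m$ edges.

Let $r\ge0$ be an integer. If $Y_0+\dots+Y_r<m$, then the first $r+1$ layers are completed, and (13) shows that the distance between $S$ and $T$ is at least $r+1$. By (14) and Markov's inequality,
$$\mathbb P\big(d_{\mathfrak m_0}(S,T)\le r\big)\le\mathbb P(Y_0+\dots+Y_r\ge m)\le C''\,\frac{r+1}{\sqrt m}.$$
This proves (B), and completes the proof of Theorem 5. $\square$
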